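\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Gh}{\hat G}
\newcommand{\sk}[1]{\langle #1\rangle}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\begin{center}
{\LARGE Random interlacements as limits of\\[1mm]
vertex-reinforced jump processes on tori}\\[4mm]
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
We run the vertex-reinforced jump process on $(\Z/N\Z)^d$ for time $uN^d$. For every weight above the critical one, it converges locally to the reinforced random interlacement at level $u$. For every other weight, it visits a vanishing fraction of the torus. For wired approximations of an arbitrary transient graph we obtain convergence in total variation, including the time spent at the wiring point. Along the way we show that the Sabot--Zeng martingale has bounded moments of all orders on every transient graph, and that the process on $\Z^d$ is recurrent at the critical weight.
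\end{abstract}

\section{Introduction}

Simple random walk on $(\Z/N\Z)^d$, $d\ge3$, run for time $uN^d$, looks locally like Sznitman's random interlacement \cite{Sz}. This is a theorem of Windisch \cite{Wi}. Merkl, Rolles and Tarr\`es \cite{MRT} constructed interlacements for the vertex-reinforced jump process (VRJP). They proved that these are the local limit of VRJP on finite subgraphs with wired boundary, provided that the time spent at the wiring point is discarded. The wiring point is central to their proof. It couples the finite-volume environments through a martingale, and it cuts the path into excursions. A torus has no such point.

In this paper we prove the limit theorem on the torus, for all weights and in the original time scale of VRJP. We also restore the missing time in the wired case. Section~\ref{sec:vrjp} introduces the random environment and states two new results about it, Section~\ref{sec:inter} describes the limit object, and Section~\ref{sec:main} contains the limit theorems.

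\subsection{VRJP and its random environment}\label{sec:vrjp}

Let $G=(V,E)$ be a connected, locally finite graph without loops. Its edges carry weights $C_{xy}=C_{yx}>0$, and $C_{xy}=0$ for non-edges. The VRJP $(Y_s)_{s\ge0}$ jumps from $x$ to $y$ at rate $C_{xy}L_y(s)$, where $L_y(s)=1+\int_0^s1_{\{Y_r=y\}}\,dr$. We write $Z$ for the same process in the \emph{exchangeable time scale} $T=\sum_x(L_x^2-1)$. The local time of $Z$ at $x$ is $\ell_x=L_x^2-1$.

An \emph{environment} is a function $g:V\to(0,\infty)$, taken up to a constant factor. Let $Q^g_x$ be the law of the Markov jump process started at $x$ that jumps from $y$ to $z$ at rate $C_{yz}g(z)/(2g(y))$. If $\beta_y$ is its total jump rate at $y$, then the operator $H=2\beta-C$ satisfies $Hg=0$. Given a potential $\beta$, we call $\varphi$ \emph{harmonic on $\Lambda$} if $H\varphi=0$ on $\Lambda$.

Sabot, Tarr\`es and Zeng \cite{STZ,SZ} introduced the law $\nu$ of a random potential $\beta$ with
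\begin{equation}\label{eq:laplace}
\int e^{-\sk{\lambda,\beta}}d\nu
=\exp\Big(-\sum_{\{x,y\}\in E}C_{xy}\big(\sqrt{(1+\lambda_x)(1+\lambda_y)}-1\big)\Big)\prod_{x\in V}\frac1{\sqrt{1+\lambda_x}}
\end{equation}
for finitely supported $\lambda\ge0$. For finite $\Lambda\subsetneq V$, the matrix $H_{\Lambda\Lambda}$ is a.s.\ positive definite. Let $\Gh_\Lambda$ be its inverse, extended by zero. Let $\psi_\Lambda$ be harmonic on $\Lambda$ and equal to $1$ off $\Lambda$. For infinite $G$, fix finite connected sets $V_n\uparrow V$ and put $\psi_n=\psi_{V_n}$, $\Gh_n=\Gh_{V_n}$.

\begin{fact}[{\cite[Theorem 1, Proposition 3]{SZ}}]\label{fact:SZ}
Under $\nu$, the sequence $\psi_n$ is a martingale with bracket $\Gh_n$. It converges a.s.\ to a harmonic function $\psi$, and $\Gh_n\uparrow\Gh<\infty$ a.s. The limits do not depend on $(V_n)$. VRJP is a.s.\ transient if and only if $\psi>0$ a.s. On $\Z^d$ with constant weights, $(\beta,\psi)$ is stationary and ergodic, and either $\psi>0$ a.s.\ or $\psi\equiv0$ a.s. In the latter case VRJP is recurrent.
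\end{fact}

We call a weighted graph \emph{transient} if VRJP on it is a.s.\ transient. By Poudevigne \cite{Po}, $\Z^d$ with constant weight $W$ is transient for $W>W_c(d)$ and recurrent for $W<W_c(d)$. Here $0<W_c(d)<\infty$ for $d\ge3$ \cite{ST,DSZ}, and $W_c(d)=\infty$ for $d\le2$.

\begin{theorem}[Moments]\label{thm:moments}
On every transient weighted graph, $\sup_n\int\psi_n(x)^q\,d\nu<\infty$ for all $x\in V$ and all $q\in\R$.
\end{theorem}

\begin{theorem}[Critical weight]\label{thm:critical}
For $d\ge3$, VRJP on $\Z^d$ with weight $W_c(d)$ is recurrent.
\end{theorem}

\paragraph{Comparison with earlier work.}
Uniform integrability of $\psi_n$ was the open problem behind the discarded time in \cite{MRT}. Rapenne \cite{Ra} proved it on $\Z^d$ for $W>W_c$, and obtained all moments on Galton--Watson trees. On $\Z^d$, any given moment is bounded for large $W$, by \cite{DSZ,SZ}. Berger, Legrand, Poudevigne and Sabot \cite{BLPS} obtained a moment of order larger than one on the transient half-space. They obtained all moments on $\Z^d$, $d\ge4$, above the critical weight of slabs. Theorem~\ref{thm:moments} contains their Conjecture~2.5, and Theorem~\ref{thm:critical} confirms a prediction in their Section~2.4. As they point out, a bounded third moment implies an invariance principle, which therefore holds for all $W>W_c$.

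The proof of Theorem~\ref{thm:moments} is a restart argument. Arguments of this type were used by Junk \cite{Ju} for directed polymers and adapted in \cite{BLPS}, where one conditions on the potential in a region and thereby removes that region from the graph. We condition on the past of the walk instead. This removes nothing and only increases the weights, so the monotonicity theorem of \cite{Po} applies after every stopping time.

\subsection{Reinforced interlacements and their levels}\label{sec:inter}

Let $G$ be transient. Given $\beta$, the process $Q^\psi$ is reversible with respect to $\psi^2$. Its Green function with respect to this measure is
\begin{equation}\label{eq:Gamma}
\Gamma(x,y)=\frac{2\Gh(x,y)}{\psi(x)\psi(y)}.
\end{equation}
Its interlacement \cite{Te}, \cite[Theorem 1.3]{MRT} is a Poisson process of two-sided trajectories with labels $t>0$. We only need the following property. The trajectories that meet a finite set $K$, watched from their entrance into $K$, have intensity
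\[
\sum_{x\in K}e_K(x)\,Q_x^\psi\otimes dt,\qquad e_K(x)=\beta_x\psi(x)^2Q^\psi_x(\text{no return to }K).
\]
We define the \emph{level} of a trajectory with label $t$ to be $u=\sqrt{1+t}-1$.

Let $\bP$ be the law of this process when $\beta\sim\nu$. For $o\in V$, let $\bP_o$ be its law when $\beta\sim\psi(o)\,\nu$ and an initial path of law $Q^\psi_o$, conditionally independent given $\beta$, is added at level $0$. By Theorem~\ref{thm:moments}, $\psi(o)\nu$ is a probability measure. It is the mixing measure of \cite{MRT}, so $\bP_o$ is the interlacement of that paper with the labels divided by $\psi(o)^2$.

The \emph{$K$-record} $(z_k,l_k,u_k)_{k\ge0}$ lists all visits to $K$, ordered first by level and then along each trajectory. Here $z_k\in K$ is the vertex visited, $l_k$ is the holding time, and $u_k$ is the level.

\subsection{Limit theorems}\label{sec:main}

For VRJP on a finite graph we define the $K$-record in the same way, with $l_k$ the holding time of $Z$. Only the meaning of $u_k$ has to be specified.

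\paragraph{Wired boundary conditions.}
Let $G_n$ be obtained from $G$ by contracting $V\setminus V_n$ to one vertex $\delta$ and adding up the weights of parallel edges. On $G_n$, let $u_k$ be the time that $Y$ has spent at $\delta$ before its $k$-th visit to $K$.

\begin{theorem}[Wired graphs]\label{thm:wired}
Let $G$ be transient, $K\subset V$ finite and $o\in K$. For VRJP on $G_n$ started at $o$, the finite-dimensional distributions of the $K$-record converge in total variation to those under $\bP_o$. For VRJP started at $\delta$, they converge in total variation to those under $\bP$.
\end{theorem}

The $K^+$-reduction of \cite{MRT} is read off from the record by inserting $\delta$ wherever $u_k$ increases, merging repeated vertices, and forgetting the $u_k$. Thus Theorem~\ref{thm:wired} contains \cite[Theorem 1.4]{MRT}. A remark in \cite[Section 3.1]{MRT} anticipated that uniform integrability would allow one to keep the time at $\delta$.

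\paragraph{The torus.}
Give all edges of $\T_N=(\Z/N\Z)^d$ the weight $W$. On $\T_N$, let $u_k$ be the time at which $Y$ begins its $k$-th visit to the window, divided by $N^d$. We identify a window $x+K$ with $K\subset\Z^d$.

\begin{theorem}[Main result]\label{thm:torus}
Let $d\ge1$ and $W>0$, and start VRJP on $\T_N$ at $0$.
\begin{enumerate}
\item[(a)] Let $W>W_c(d)$. Let $K\subset\Z^d$ be finite with $0\in K$. Let $x_N^0=0,x_N^1,\dots,x_N^m\in\T_N$ have pairwise distances tending to infinity. Then the records of the windows $x_N^i+K$ converge jointly, in the sense of finite-dimensional distributions, to $m+1$ independent $K$-records on $\Z^d$. The limit has law $\bP_0$ for $i=0$ and law $\bP$ for $i\ge1$.
\item[(b)] Let $W\le W_c(d)$. For every $u>0$, the expected number of vertices visited up to time $uN^d$ is $o(N^d)$.
\end{enumerate}
\end{theorem}

In words, time $uN^d$ on the torus corresponds exactly to level $u$, with no constant depending on $W$ or $d$. For example, in case (a) a window far from the starting point is still unvisited at time $uN^d$ with limiting probability
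\[
\int\exp\Big(-(u^2+2u)\sum_{x\in K}e_K(x)\Big)d\nu .
\]
Our arguments give no rate of convergence.

\paragraph{Organization of the article.}
Section~\ref{sec:env} concerns the environment and proves Theorems~\ref{thm:moments} and~\ref{thm:critical}. Section~\ref{sec:proofs} proves the limit theorems. Two identities for the local times are derived in Appendix~\ref{sec:app}. Throughout, $\eta(f)=\sk{\eta,f}=\sum_x\eta(x)f(x)$, and $B(x,r)$ is the ball for the graph distance, with $B(r)=B(0,r)$. Results of \cite{BLPS,MRT,Po} are numbered as in the arXiv versions.

\section{Estimates for the random environment}\label{sec:env}

\subsection{The environment on a finite graph}

In this subsection $G$ is finite.

\begin{fact}\label{fact:finite}
There are probability measures $\rho_o$, $o\in V$, on environments with the following properties.
\begin{enumerate}
\item[(a)] {\rm\cite[Theorem 2]{ST}} The process $Z$ started at $o$ has law $\int Q^g_o\,\rho_o(dg)$. Moreover, $d\rho_x/d\rho_o=g(x)/g(o)$.
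\item[(b)] {\rm\cite{STZ}} Under $\rho_o$, the Laplace transform of the total jump rates $\beta$ is \eqref{eq:laplace} with the factor $(1+\lambda_o)^{-1/2}$ omitted.
\item[(c)] {\rm\cite[Lemma 5]{SZ}, \cite{LW,DMR}} Let $o\in J\subset V$, $U=V\setminus J$, and $C^J_{xy}=C_{xy}+(C\Gh_UC)_{xy}$ for distinct $x,y\in J$. Under $\rho_o$ and given $\beta_U$, the restriction $g|_J$ has the law $\rho_o$ for the weights $C^J$. Under $Q^g$, the trace of the walk on $J$ has jump rates $C^J_{xy}g(y)/(2g(x))$. Thus, given $\beta_U$, the trace of VRJP on $J$ is a VRJP with weights $C^J$.
\item[(d)] {\rm\cite[Lemma 4]{SZ}, \cite{LW}, in this form \cite{WZ}} Let $g\sim\rho_o$ and let $\gamma$ be an independent Gamma$(\frac12,1)$ variable. For every probability vector $\eta$, the variable $\sk{\eta,(H+2\gamma1_{\{o\}})^{-1}\eta}$ has the law of $1/(2\gamma)$.
\item[(e)] {\rm\cite[Theorem 6]{Po}} For every probability vector $\eta$ and every convex $f$, the integral $\int f(\eta(g)/g(o))\,d\rho_o$ is non-increasing in the weights.
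\end{enumerate}
\end{fact}

We write $P_o$ and $E_o$ for the joint law of $g\sim\rho_o$ and the walk, and $(\F_s)$ for the filtration of the walk alone. We collect some consequences of Fact~\ref{fact:finite}.

By (b), under $\rho_o$ the variable $2\beta_o=\sum_yC_{oy}g(y)/g(o)$ is inverse Gaussian, with mean and variance both equal to $\sum_yC_{oy}$. Define the \emph{effective weight} $w(x,y)=C_{xy}^{\{x,y\}}$. By (b), it has the same law under $\rho_x$ and $\rho_y$. By (c), under $\rho_x$ and given $w=w(x,y)$, the ratio $\zeta=g(y)/g(x)$ is inverse Gaussian with mean $1$ and variance $1/w$. For integers $k\ge0$ this law satisfies
\begin{equation}\label{eq:IG}
E[\zeta^{k+1}\mid w]=E[\zeta^{-k}\mid w]\le c_k(1+w^{-k}).
\end{equation}
Since $w(x,y)\ge C_{xy}$, part (a) gives, for neighbors $x,y$,
\begin{equation}\label{eq:edge}
E_o\Big|\frac{g(x)-g(y)}{g(o)}\Big|=E_x|1-\zeta|\le C_{xy}^{-1/2}.
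\end{equation}

Let $z\notin\Lambda$. The values of $g$ on $\Lambda$ are linear combinations of its values off $\Lambda$, with coefficients determined by $\beta_\Lambda$. By (c) and (a), $E_z[g(y)/g(z)\mid\beta_\Lambda]=1$ for $y\notin\Lambda$. Hence
\begin{equation}\label{eq:cond}
E_z[g/g(z)\mid\beta_\Lambda]=\psi_\Lambda,\qquad
\rho_o(\beta_\Lambda\in\cdot\,)=\psi_\Lambda(o)\,\rho_z(\beta_\Lambda\in\cdot\,).
\end{equation}

Now let the graph be obtained from an infinite one by contracting the complement of $\Lambda$ to $\delta$. Under $\rho_\delta$, the vector $\beta_\Lambda$ has the same law as under $\nu$, and $g/g(\delta)=\psi_\Lambda$. We write $E$ for expectation under $\nu$. Then $E[\psi_{\Lambda'}\mid\beta_\Lambda]=\psi_\Lambda$ for $\Lambda\subset\Lambda'$. For probability vectors $\eta$, the bracket property in Fact~\ref{fact:SZ} reads
\begin{equation}\label{eq:bracket}
E\big(\eta(\psi_\Lambda)-1\big)^2=E\sk{\eta,\Gh_\Lambda\eta}.
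\end{equation}

The following restart property is well known; see the remark at the end of \cite[Section 1.3]{MRT}.

\begin{lemma}\label{le:restart}
Let $\tau$ be a finite stopping time and $\theta=L(\tau)$. Given $\F_\tau$, the process $(Y_{\tau+s},L(\tau+s)/\theta)_{s\ge0}$ is a time change of a VRJP with weights $C_{xy}\theta_x\theta_y$ started at $Y_\tau$, together with its local times.
\end{lemma}
\begin{proof}
Put $L'=L/\theta$. Per unit increase of $L'_x$, the walk jumps from $x$ to $y$ at rate $\theta_xC_{xy}L_y=C_{xy}\theta_x\theta_yL'_y$.
\end{proof}

\subsection{Moments of the martingale}

\begin{lemma}[Moment criterion]\label{le:criterion}
For every integer $p\ge1$ there is $\varepsilon_p>0$ with the following property. Consider a finite graph with a vertex $\delta$, a connected set $S\not\ni\delta$, a vertex $o\in S$, and a number $\kappa\ge1$. Suppose that
\begin{equation}\label{eq:hyp}
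E'_\delta\,|g(o)/g(\delta)-1|\le\varepsilon_p
\end{equation}
for all weights $C'\ge C$ that are at least $\kappa$ on the edges inside $S\cup\{\delta\}$. Then
\[
E_\delta[(g(o)/g(\delta))^q]\le A\qquad\text{for }-p\le q\le p+1.
\]
The constant $A$ depends only on $p$, $\kappa$, $|S|$, a lower bound $c>0$ for the weights of the edges inside $S\cup\{\delta\}$, and an upper bound for $\sum_yC_{xy}$, $x\in S$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a local time.}
Let $\tau_\delta$ be the hitting time of $\delta$ and $w=w(o,\delta)$. By Fact~\ref{fact:finite}(c), under $P_o$ and given $w$, the variable $L_o(\tau_\delta)-1$ is exponential with parameter $w$. So $p!\,E_o[w^{-p}]=E_o[(L_o(\tau_\delta)-1)^p]$. By \eqref{eq:IG}, it suffices to bound $E_o[L_o(\tau_\delta)^p]$.

Let $m(w)=E[|\zeta-1|\mid w]$ for the inverse Gaussian law above. This function is positive, and it is non-increasing by Fact~\ref{fact:finite}(e) for two vertices. For any weights and any $a>0$,
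\[
P_o(L_o(\tau_\delta)>2)=E_o[e^{-w}]\le e^{-a}+\frac{E_\delta|g(o)/g(\delta)-1|}{m(a)}.
\]
Choose $a$ and then $\varepsilon_p$ so that $e^{-a}+\varepsilon_p/m(a)\le2^{-p-1}$.

\emph{Step 2: restarting.}
Put $b=\max(1,\kappa/c)$. Let $\sigma$ be the first time at which $L_x\ge b$ for all $x\in S$, and let
\[
\sigma_k=\inf\{s:L_o(s)>2^kL_o(\sigma)\},\qquad k\ge0 .
\]
These times are finite since the graph is finite. At time $\sigma_k\ge\sigma$ the walk is at $o$. The weights $C_{xy}L_x(\sigma_k)L_y(\sigma_k)$ dominate $C$, and they are at least $\kappa$ inside $S\cup\{\delta\}$. By Lemma~\ref{le:restart}, \eqref{eq:hyp} and Step~1,
\[
P_o(\sigma_{k+1}<\tau_\delta\mid\F_{\sigma_k})\le2^{-p-1}1_{\{\sigma_k<\tau_\delta\}}.
\]
Therefore $P_o(L_o(\tau_\delta)>2^kL_o(\sigma)\mid\F_\sigma)\le2^{-k(p+1)}$. Summing over $k$ gives
\[
E_o[L_o(\tau_\delta)^p]\le(1+2^{p+1})\,E_o[L_o(\sigma)^p].
\]

\emph{Step 3: the local time at $\sigma$.}
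It remains to bound, for each $x\in S\setminus\{o\}$, the $p$-th moment of $\ell_o$ at the time when $\ell_x$ reaches $b^2$. Now put $w=w(o,x)$ and $\zeta=g(x)/g(o)$. Under $Q_o^g$, the trace on $\{o,x\}$ jumps to $x$ at rate $w\zeta/2$ and back at rate $w/(2\zeta)$. So the local time in question is a sum of $1+\Pi$ independent exponential variables of mean $2/(w\zeta)$, where $\Pi$ is an independent Poisson variable of mean $b^2w/(2\zeta)$. Its $L^p(Q_o^g)$-norm is at most $c'_p\big((w\zeta)^{-1}+b^2\zeta^{-2}\big)$.

By \eqref{eq:IG}, we only need negative moments of $w$. Take a self-avoiding path $o=x_0,\dots,x_j=x$ in $S$. The expansion of $\Gh$ as a sum over paths gives
\[
w\ge\prod_{i=0}^{j-1}C_{x_ix_{i+1}}\prod_{i=1}^{j-1}(2\beta_{x_i})^{-1}.
\]
By Fact~\ref{fact:finite}(b), each moment of $\beta_{x_i}$ is bounded in terms of $\sum_yC_{x_iy}$. H\"older's inequality finishes the proof.
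\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Fix $o\in V$ and $p\ge1$. We find $S$ and $\kappa$ such that \eqref{eq:hyp} holds on $G_n$ for all large $n$. This bounds the moments for large $n$, and Jensen's inequality covers the remaining $n$.

Let $S$ consist of a set $V_m\ni o$ and its neighbors. Take $n$ so large that $S$ is not adjacent to $\delta$. By Fact~\ref{fact:finite}(e), it suffices to consider the weights $C'$ equal to $\max(C,\kappa)$ inside $S$ and to $C$ elsewhere. Put
\[
U=V_n\setminus S,\qquad \eta(x)=C^{S\cup\{\delta\}}_{x\delta}\quad(x\in S),\qquad w_S=\sum_{x\in S}\eta(x).
\]
The joint law of $\beta_U$ and $\eta$ does not depend on the weights inside $S$. Condition on $\beta_U$ and use Fact~\ref{fact:finite}(c). Then $\eta(g)/g(\delta)$ has mean and variance $w_S$. Applying \eqref{eq:edge} along paths in $S$, we get
\begin{equation}\label{eq:wS}
E'_\delta|g(o)/g(\delta)-1|\le|S|\,\kappa^{-1/2}+E\min(2,w_S^{-1/2}).
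\end{equation}

We show that $w_S$ is large, working with the original weights. Since $\eta(\psi_n)$ has conditional mean $w_S$, for $a>0$ we have
\[
\nu(w_S\le a)\le a^{-1}+\nu\big(\eta(\psi_n)\le a^2\big).
\]
Taking a Schur complement shows that $\eta=(\Gh_n|_{S\times S})^{-1}\psi_n|_S$. Define $\xi(y)=(\Gh_mC)(o,y)$ for $y\in S\setminus V_m$, and $\xi=0$ elsewhere. Then $\xi(\varphi)=\varphi(o)$ for every $\varphi$ harmonic on $V_m$. Applied to $\psi_n$, to $\Gh_n(o,\cdot)-\Gh_m(o,\cdot)$, and to $\Gh_n(y,\cdot)$ with $y\notin V_m$, this yields
\[
\xi(\psi_n)=\psi_n(o),\qquad \sk{\xi,\Gh_n\xi}=\Gh_n(o,o)-\Gh_m(o,o).
\]
By the Cauchy--Schwarz inequality,
\[
\eta(\psi_n)=\sk{\psi_n|_S,(\Gh_n|_{S\times S})^{-1}\psi_n|_S}\ge\frac{\psi_n(o)^2}{\Gh(o,o)-\Gh_m(o,o)}.
\]
As $n\to\infty$ and then $m\to\infty$, the right-hand side tends to infinity a.s., because $\psi(o)>0$ and $\Gh(o,o)<\infty$. So we can fix $m$ such that the last term in \eqref{eq:wS} is at most $\varepsilon_p/2$ for all large $n$. Finally take $\kappa=\max(1,(2|S|/\varepsilon_p)^2)$.
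\end{proof}

In particular, on a transient graph $\psi(x)$ has finite moments of all real orders, $\psi_n(x)\to\psi(x)$ in every $L^p$, and $E[\psi\mid\beta_\Lambda]=\psi_\Lambda$.

\subsection{Harmonic functions on $\Z^d$}

For large $W$, Gerard \cite{Ge} used regularity theory for random conductances to identify the positive harmonic functions. Theorem~\ref{thm:moments} makes this theory available for all transient weights.

\begin{lemma}\label{le:reg}
Suppose that $\Z^d$ with constant weight $W$ is transient. There are constants $A,\alpha>0$ and a $\nu$-a.s.\ finite $r_0$ such that the following holds for all integers $r\ge r_0$ and $R\ge4r$. Let $\varphi,\varphi'$ be defined on $B(R+1)$ and harmonic on $B(R)$, with $\varphi>0$. Then
\begin{align}
\max_{B(R/2)}\varphi/\psi&\le A\min_{B(R/2)}\varphi/\psi,\label{eq:harnack}\\
\osc_{B(r)}(\varphi'/\varphi)&\le A\,(r/R)^\alpha\osc_{B(R+1)}(\varphi'/\varphi),\label{eq:holder}\\
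\max_{B(r)}\varphi/\psi&\le\big(1+A(r/R)^\alpha\big)\min_{B(r)}\varphi/\psi.\label{eq:liouville}
\end{align}
\end{lemma}
\begin{proof}
The function $\varphi/\psi$ is harmonic in the usual sense for the conductances $\omega_{xy}=W\psi(x)\psi(y)$. We use the Harnack inequality of Andres, Deuschel and Slowik \cite[Theorem 1.3]{ADS}. It states that a positive $\omega$-harmonic function on $B(R)$ varies by at most a bounded factor on $B(R/2)$. The bound depends only on $d$ and on upper bounds for the averages of $(\sum_{y\sim x}\omega_{xy})^{2d}$ and $(\sum_{y\sim x}\omega_{xy}^{-1})^{2d}$ over $x\in B(R)$. By Theorem~\ref{thm:moments} and the ergodic theorem, these averages converge a.s.\ to finite constants. This proves \eqref{eq:harnack} for all $R\ge r_0$.

Let $f=\varphi'/\varphi$ and $r_0\le s\le R/4$. Apply \eqref{eq:harnack} with radius $2s$ to $\varphi$ and to $(f-a)\varphi$, where $a<\min_{B(4s)}f$. Letting $a$ increase to this minimum gives
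\[
\osc_{B(s)}f\le(1-A^{-2})\osc_{B(4s)}f.
\]
Iteration gives \eqref{eq:holder}, after enlarging $A$. Applying \eqref{eq:holder} to $\varphi/\psi$ with radius $\lfloor R/2\rfloor-1$, and then \eqref{eq:harnack}, gives \eqref{eq:liouville} after enlarging $A$ again.
\end{proof}

\subsection{Recurrence at the critical weight}

We use a continuity argument with a forbidden interval, a device familiar from the lace expansion \cite{HS}.

\begin{proof}[Proof of Theorem \ref{thm:critical}]
Suppose that $\Z^d$ is transient for the weight $W$. We show that it is transient for some smaller weight. Write $E^v$ for expectation under $\nu$ with constant weight $v\in[W/2,W]$. Let $\eta^x_r$ be the uniform distribution on $x+[-r,r]^d$, and let $\varepsilon=\min(\varepsilon_4,1)/4$. By the ergodic theorem there is $r_1$ with $E^W|\eta^0_r(\psi)-1|\le\varepsilon/2$ for all $r\ge r_1$. For a cube $\Lambda$ put
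\[
F_\Lambda(v)=\max_{x\in\Z^d}E^v|\eta^x_{r_1}(\psi_\Lambda)-1|.
\]
Jensen's inequality gives $F_\Lambda(W)\le\varepsilon/2$.

The function $F_\Lambda$ is continuous. Indeed, the law of $\beta_\Lambda$ is weakly continuous in $v$ by \eqref{eq:laplace}. Also, $\psi_\Lambda$ is continuous in $(\beta,v)$ on the open set where $H_{\Lambda\Lambda}$ is positive definite. Finally, $\psi_\Lambda(x)\ge0$ has mean one for every $v$, which gives uniform integrability along convergent sequences of weights.

We shall find $v_0<W$, independent of $\Lambda$, such that
\begin{equation}\label{eq:boot}
v\in[v_0,W]\text{ and }F_\Lambda(v)\le3\varepsilon\quad\Longrightarrow\quad F_\Lambda(v)\le2\varepsilon .
\end{equation}
By continuity, $F_\Lambda(v_0)\le2\varepsilon$ then holds for all $\Lambda$. Fatou's lemma gives $E^{v_0}|\eta_{r_1}^0(\psi)-1|<1$. So $\psi$ does not vanish a.s., and $v_0$ is transient by Fact~\ref{fact:SZ}.

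\emph{Step 1: moments.}
Assume $F_\Lambda(v)\le3\varepsilon$. For $x\in\Lambda$, contract $\Lambda^c$ to $\delta$ and take
\[
S=\Lambda\cap(x+[-r_1,r_1]^d),\qquad \kappa=(2r_1+1)^{2d}\varepsilon^{-2}.
\]
View $\eta_{r_1}^x$ as a distribution on $S\cup\{\delta\}$. If it charges $\delta$, then $S$ is adjacent to $\delta$. By Fact~\ref{fact:finite}(e) and \eqref{eq:edge}, the left-hand side of \eqref{eq:hyp} at $o=x$ is at most $3\varepsilon+|S|\kappa^{-1/2}\le\varepsilon_4$. Lemma~\ref{le:criterion} yields
\begin{equation}\label{eq:four}
E^v[\psi_\Lambda(x)^{\pm4}]\le A\qquad(x\in\Z^d),
\end{equation}
with $A$ independent of $\Lambda$ and of $v\in[W/2,W]$.

\emph{Step 2: large averages.}
As $d\ge3$, there is a unit flow $\theta_0$ from $0$ to infinity with $\sum_e\theta_0(e)^2<\infty$. Let $\theta_y$ be its translate by $y$. For $f$ supported in $\Lambda$, with a suitable sign convention for the gradient,
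\[
f(y)=\sum_e\theta_y(e)\nabla f(e),\qquad
\sk{\psi_\Lambda f,H\psi_\Lambda f}=v\sum_{e=\{z,z'\}}\psi_\Lambda(z)\psi_\Lambda(z')\,\nabla f(e)^2 .
\]
Since $\sk{\eta,\Gh_\Lambda\eta}=\sup_f\eta(\psi_\Lambda f)^2/\sk{\psi_\Lambda f,H\psi_\Lambda f}$, the Cauchy--Schwarz inequality gives
\[
\sk{\eta,\Gh_\Lambda\eta}\le\sum_{e=\{z,z'\}}\frac{\big(\sum_y\eta(y)\psi_\Lambda(y)\theta_y(e)\big)^2}{v\,\psi_\Lambda(z)\psi_\Lambda(z')}.
\]
Using \eqref{eq:bracket}, \eqref{eq:four} and H\"older's inequality, we obtain
\[
E^v\big(\eta^x_r(\psi_\Lambda)-1\big)^2\le\frac{2A}W\sum_e\Big(\sum_y\eta^0_r(y)|\theta_y(e)|\Big)^2 .
\]
Averages of an $\ell^2$ function over growing cubes tend to zero in $\ell^2$. So there is $r_2\ge r_1$, independent of $\Lambda$ and $v$, such that \eqref{eq:four} implies
\begin{equation}\label{eq:large}
E^v|\eta^x_{r_2}(\psi_\Lambda)-1|\le\varepsilon/2\qquad(x\in\Z^d).
\end{equation}

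\emph{Step 3: comparing the two averages.}
Put $\xi=\eta^0_{r_1}-\eta^0_{r_2}$ and $\bar\eta=(\eta^0_{r_1}+\eta^0_{r_2})/2$, and let $R>dr_2$. For $y$ in the outer boundary of $B(R)$, let $\chi_y$ be harmonic on $B(R)$ with boundary values $1_{\{y\}}$. Define
\[
X_R=\max_y\frac{|\xi(\chi_y)|}{\bar\eta(\chi_y)}\le2,\qquad D_R(v)=E^v\big[X_R\,\bar\eta(\psi_{B(R)})\big].
\]
If $\Lambda\supset B(R)$, then $\psi_\Lambda$ is a positive combination of the $\chi_y$ on $B(R)$. Thus $|\xi(\psi_\Lambda)|\le X_R\,\bar\eta(\psi_\Lambda)$, and conditioning on $\beta_{B(R)}$ gives
\[
E^v|\xi(\psi_\Lambda)|\le D_R(v).
\]
By Jensen's inequality this bound holds for all finite $\Lambda$, and hence also for all translates of $\xi$.

At $v=W$, inequality \eqref{eq:liouville} with radius $R-1$ shows that $X_R\to|\xi(\psi)|/\bar\eta(\psi)$ a.s. Hence $D_R(W)\to E^W|\xi(\psi)|\le\varepsilon$. Fix $R$ with $D_R(W)<3\varepsilon/2$. Like $F_\Lambda$, the function $D_R$ is continuous. So $D_R\le3\varepsilon/2$ on some interval $[v_0,W]$ with $W/2\le v_0<W$. Together with \eqref{eq:large}, this proves \eqref{eq:boot}.
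\end{proof}

\section{Proofs of the limit theorems}\label{sec:proofs}

\subsection{Wired boundary conditions}\label{sec:wired}

We first describe the $K$-record of the interlacement given $\beta$, using labels $t$ in place of levels. For $x,y\in K$, let $q(x,y)$ be the $Q^\psi_x$-probability that the walk returns to $K$ and that its first return is at $y$. Write $e=e_K$ and $|e|=\sum_xe(x)$. The record evolves as follows.

\begin{quote}
At $x$, hold for an exponential time with parameter $\beta_x$. With probability $q(x,y)$, move to $y$ and keep the label. With the remaining probability, make a \emph{renewal}: increase the label by an exponential variable with parameter $|e|$, and move to a point with law $e/|e|$.
\end{quote}
All these choices are independent. Under $\bP_o$ the record starts at $o$ with label $0$. Under $\bP$ it starts with a renewal. Decomposing the Green function according to the visits to $K$ gives
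\begin{equation}\label{eq:q}
(\Gamma|_{K\times K})^{-1}=\diag(\beta\psi^2)(I-q),\qquad e=(\Gamma|_{K\times K})^{-1}\mathbf 1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:wired}]
On $G_n$, consider the walk in the environment $\psi_n$, and let its label be $\ell_\delta=L_\delta^2-1$. Let $q_n(x,y)$ be the probability to return to $K$ at $y$ before hitting $\delta$. By reversibility \cite[Lemma 3.1]{MRT}, excursions from $\delta$ that enter $K$ at $x$ occur at rate
\[
e_n(x)=\beta_x\psi_n(x)^2\Big(1-\sum_yq_n(x,y)\Big)
\]
per unit of $\ell_\delta$. So the record has the above description with parameters $(q_n,e_n)$.

These parameters satisfy \eqref{eq:q} with $\psi_n$ in place of $\psi$ and with the Green function $2\Gh_n(x,y)/(\psi_n(x)\psi_n(y))$. Hence $(q_n,e_n)\to(q,e)$ $\nu$-a.s., and $|e|>0$. By Scheff\'e's lemma, the conditional finite-dimensional distributions converge in total variation.

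For the start at $\delta$, the potential on $V_n$ is distributed as under $\nu$. For the start at $o$, it is distributed as under $\psi_n(o)\nu$, by \eqref{eq:cond}. Since $\psi_n(o)\to\psi(o)$ in $L^1(\nu)$, integration over $\beta$ gives both claims.
\end{proof}

Let $\ell^{\,t}_o$ be the total time spent at $o$ by the interlacement trajectories with label at most $t$.

\begin{lemma}\label{le:mean}
$\bE\sqrt{1+\ell_o^{\,t}}=\sqrt{1+t}$.
\end{lemma}
\begin{proof}
Run VRJP on $G_n$ from $\delta$ until $\ell_\delta=t$. At that time $L_o$ has mean $\sqrt{1+t}$, by Lemma~\ref{le:identities}(a). Its second moment is $1+tE[\psi_n(o)^2]$, since $\psi_n^2$ is reversible for the walk and $\psi_n(\delta)=1$. This is bounded in $n$. By Theorem~\ref{thm:wired}, $L_o$ converges in law to $\sqrt{1+\ell^{\,t}_o}$.
\end{proof}

\subsection{The environment on the torus}

In this subsection and the next, $W>W_c(d)$, so $d\ge3$. Let $g\sim\rho_0$ on $\T_N$, normalized by $\sum_xg(x)=N^d$. Put
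\[
M=\sum_xg(x)^2\ge N^d,\qquad\pi=\frac{g^2}{M},\qquad
\cE(f)=\tfrac12\sk{gf,Hgf}=\frac W2\sum_{e=\{x,y\}}g(x)g(y)\nabla f(e)^2 .
\]
We write $o(1)$ for random variables that tend to zero in probability. We write $N^{o(1)}$ for random variables that are, for each $\varepsilon>0$, at most $N^\varepsilon$ with probability tending to one.

Let $R=\lfloor N/4\rfloor$ and $x\in\T_N$. By Fact~\ref{fact:finite}(b) and \eqref{eq:cond}, on an enlarged probability space we can extend $\beta(x+\cdot)$ from $B(R)$ to a potential on $\Z^d$. Its law is $\psi(y)\nu$ if $x+y=0$ for some $y\in B(R)$, and $\nu$ otherwise. Let $\psi^x$ be the corresponding function $\psi$, moved back to $B(x,R+1)$. It is harmonic on $B(x,R)$. The densities $\psi(y)$ are bounded in $L^2(\nu)$. So moment bounds and convergence in probability under $\nu$ carry over to these extensions, uniformly in $x$ and $N$.

Call a possibly random probability vector $\mu$ on $\T_N$ \emph{spread} if $\max\mu\le N^{1/2-d}N^{o(1)}$.

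\begin{lemma}\label{le:flat}
The variables $M/N^d$ are tight, and $\max_x g(x)^{\pm1}\le N^{o(1)}$. Let $\bar f$ be the uniform average of $f$. For spread $\mu$, simultaneously for all $f$,
\begin{equation}\label{eq:poincare}
\mu\big((f-\bar f)^2\big)\le N^{-1/2}N^{o(1)}\cE(f),\qquad(\osc f)^2\le N^{o(1)}\cE(f).
\end{equation}
\end{lemma}
\begin{proof}
Cover $\T_N$ by a bounded number of balls $B(x_i,R/8)$, and put $a_i=g(x_i)/\psi^{x_i}(x_i)$. By \eqref{eq:harnack}, with probability tending to one,
\begin{equation}\label{eq:cover}
A^{-1}a_i\psi^{x_i}\le g\le A\,a_i\psi^{x_i}\quad\text{on }B(x_i,R/2)\text{ for all }i .
\end{equation}
If two of the small balls meet or are adjacent, then $x_j\in B(x_i,R/2)$. Evaluating \eqref{eq:cover} at $x_j$ shows that $a_j/a_i$ is tight. By connectedness, all ratios $a_j/a_i$ are tight.

By Theorem~\ref{thm:moments}, the averages of $\psi^{x_i}$, $1/\psi^{x_i}$ and $(\psi^{x_i})^2$ over $B(x_i,R/2)$ are tight. By a union bound, their maxima are $N^{o(1)}$. The normalization of $g$ now shows that $a_i$ and $1/a_i$ are tight, and \eqref{eq:cover} gives the first two claims.

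In particular $\sum_e\nabla f(e)^2\le N^{o(1)}\cE(f)$. So \eqref{eq:poincare} follows from the standard inequalities
\[
\sum_x(f(x)-\bar f)^2\le c\,N^2\sum_e\nabla f(e)^2,\qquad(\osc f)^2\le c\sum_e\nabla f(e)^2
\]
on $\T_N$. The second one says that effective resistances are bounded for $d\ge3$.
\end{proof}

In particular, $\pi$ is spread. For any spread $\mu$ and $\mu'$,
\begin{equation}\label{eq:two}
|\mu(f)-\mu'(f)|^2\le N^{-1/2}N^{o(1)}\cE(f).
\end{equation}
Fix any sequence $x_N\in\T_N$. Let $r_N=\lceil N^{1-1/(2d)}\rceil$, and let $\eta$ be uniform on $B(x_N,r_N)$. This vector is spread.

So far we know that $g$ is locally a tight multiple of $\psi^x$. The next lemma shows that the multiple is the same all over the torus.

\begin{lemma}\label{le:lro}
$\eta(g)=1+o(1)$.
\end{lemma}
\begin{proof}
With $\gamma$ as in Fact~\ref{fact:finite}(d), define the random norm $\|\xi\|^2=\sk{\xi,(H+2\gamma1_{\{0\}})^{-1}\xi}$. Let $\eta'$ be uniform on $\T_N$, and put $a=\eta(g)\le N^{o(1)}$ and $\xi=\eta-a\eta'$. Then $\xi(gf)=a(\mu(f)-\mu'(f))$ with the spread vectors $\mu=\eta g/a$ and $\mu'=\eta'g$. By \eqref{eq:two},
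\[
\|\xi\|^2=\sup_{f\ne0}\frac{\xi(gf)^2}{2\cE(f)+2\gamma g(0)^2f(0)^2}=o(1).
\]
Put $X=\|\eta\|$, $X'=\|\eta'\|$ and $X''=\|(\eta+\eta')/2\|$. The triangle inequality gives
\[
X=aX'+o(1),\qquad X''=\tfrac12(1+a)X'+o(1)=\tfrac12(X+X')+o(1).
\]
By Fact~\ref{fact:finite}(d), each of $X,X',X''$ has the law of $(2\gamma)^{-1/2}$. Therefore
\[
E_0\big(e^{-X/2}-e^{-X'/2}\big)^2=2E_0e^{-X''}-2E_0e^{-(X+X')/2}\longrightarrow0 .
\]
Since $X$, $X'$ and $1/X'$ are tight, we get $X-X'=o(1)$ and then $a=1+o(1)$.
\end{proof}

For $D\subsetneq\T_N$, every $f$ splits uniquely as $f=f_0+f_1$, where $f_0$ is supported in $D$ and $gf_1$ is harmonic on $D$. Then $\cE(f)=\cE(f_0)+\cE(f_1)$. The inverse of $\cE$ on functions supported in $D$ is
\[
\Gamma_D(x,y)=\frac{2\Gh_D(x,y)}{g(x)g(y)}.
\]
Suppose that $D^c$ contains a fixed positive fraction of the torus. Applying \eqref{eq:two} to $\pi$ and the uniform distribution on $D^c$ gives
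\begin{equation}\label{eq:pif0}
|\pi(f_0)|\le o(1)\,\cE(f)^{1/2}.
\end{equation}
Here and below, the terms $o(1)$ do not depend on $f$.

\begin{lemma}\label{le:local}
Let $R_N\to\infty$ with $R_N\le R$. Let $D=B(x_N,R_N)$ and $z=x_N+y$ with $y\in\Z^d$ fixed. Then $g(z)=\psi_D(z)+o(1)$. Moreover, for all $f$ such that $gf$ is harmonic on $D$,
\begin{equation}\label{eq:local}
|f(z)-\pi(f)|\le o(1)\,\cE(f)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:liouville}, there is a random $a_N$ with $g=(1+o(1))a_N\psi^{x_N}$ uniformly on $B(x_N,r_N)$. The ergodic theorem gives $\eta(\psi^{x_N})=1+o(1)$. So $a_N=1+o(1)$ by Lemma~\ref{le:lro}. As $\psi^{x_N}(z)-\psi_D(z)=o(1)$, the first claim follows. It also follows that $1/g(z)$ is tight.

For the second claim, split $f=f_0+f_1$ with respect to the larger ball $D'=B(x_N,R)$. Apply \eqref{eq:holder} with $\varphi=g$ and $\varphi'=gf_1$, and then \eqref{eq:poincare}. This gives
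\[
|f_1(z)-\eta(f_1)|\le N^{-\alpha/(2d)}N^{o(1)}\cE(f)^{1/2}.
\]
The terms $|\eta(f_1)-\pi(f_1)|$ and $|\pi(f_0)|$ are bounded by \eqref{eq:two} and \eqref{eq:pif0}.

It remains to bound $f_0(z)$. The function $f_0$ is supported in $D'$, and $gf_0$ is harmonic on $D$. Hence $f_0(z)=\cE(f_0,\Gamma_{D'}(z,\cdot)-\Gamma_D(z,\cdot))$, and the Cauchy--Schwarz inequality gives
\[
f_0(z)^2\le\big(\Gamma_{D'}(z,z)-\Gamma_D(z,z)\big)\cE(f_0).
\]
The first factor is $o(1)$, because $\Gh_{B(r)}(y,y)$ converges $\nu$-a.s.\ to a finite limit as $r\to\infty$.
\end{proof}

\subsection{Convergence of Green functions}

Take windows as in Theorem~\ref{thm:torus}(a), and let $K_N=\bigcup_i(x_N^i+K)$. Choose $R_N\to\infty$ with $R_N=o(N)$ and $4R_N$ at most the smallest distance between the points $x_N^i$. Let $D=\bigcup_iB(x_N^i,R_N)$.

By Fact~\ref{fact:finite}(b) and \eqref{eq:cond}, the potentials in these balls are independent. We extend them to independent potentials on $m+1$ copies of $\Z^d$. The copy $i=0$ has law $\psi(0)\nu$, and the others have law $\nu$. From now on, $\psi$, $\Gamma$, $q$ and $e$ refer to the disjoint union of these copies, and $K_N$ is identified with the union of the copies of $K$. Thus $\Gamma$ is block diagonal. The laws of these objects do not depend on $N$. By Lemma~\ref{le:local},
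\begin{equation}\label{eq:gpsi}
g=\psi+o(1),\qquad\Gamma_D=\Gamma+o(1)\qquad\text{on }K_N .
\end{equation}

For $\lambda>0$, let $\Gamma_{N,\lambda}$ be the inverse of the quadratic form $\cE(f)+\lambda\pi(f^2)$. It is the Green function, with respect to $g^2$, of the walk $Q^g$ killed at rate $\lambda/M$.

\begin{lemma}\label{le:green}
For $x,y\in K_N$ we have $\Gamma_{N,\lambda}(x,y)=\Gamma(x,y)+\lambda^{-1}+o(1)$.
\end{lemma}
\begin{proof}
Let $\xi$ be a fixed vector on $K_N$. Optimizing first over the constant $\pi(f)$, we obtain
\begin{align*}
\sk{\xi,\Gamma_{N,\lambda}\xi}&=\sup_f\big\{2\xi(f)-\cE(f)-\lambda\pi(f^2)\big\}\\
&=\frac{\xi(\mathbf 1)^2}\lambda+\sup_f\big\{2\xi(f-\pi(f))-\cE(f)-\lambda\operatorname{Var}_\pi(f)\big\}.
\end{align*}
By \eqref{eq:poincare}, $\operatorname{Var}_\pi(f)\le o(1)\cE(f)$. Split $f=f_0+f_1$ with respect to $D$. By \eqref{eq:pif0} and by \eqref{eq:local} applied to $f_1$,
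\[
|\xi(f-\pi(f))-\xi(f_0)|\le o(1)\,\cE(f)^{1/2}.
\]
The functional $f\mapsto\xi(f_0)$ has squared norm $\sk{\xi,\Gamma_D\xi}$ with respect to $\cE$, and this is tight. So the last supremum equals $\sk{\xi,\Gamma_D\xi}+o(1)$. Now use \eqref{eq:gpsi} and polarization.
\end{proof}

\subsection{Proof of Theorem \ref{thm:torus}}

\begin{proof}[Proof of part (a)]
\emph{Step 1: convergence with a random clock.}
We first label the visits to $K_N$ by $T/M$, where $T$ is the exchangeable time. For $x,y\in K_N$ put
\[
q_{N,\lambda}(x,y)=Q^g_x\big[e^{-\lambda\Delta/M};\ \text{the next visit to }K_N\text{ is at }y\big],
\]
where $\Delta$ is the time from leaving $x$ to that visit. As in \eqref{eq:q},
\[
(\Gamma_{N,\lambda}|_{K_N\times K_N})^{-1}=\diag(\beta g^2)(I-q_{N,\lambda})+\lambda\diag(g^2)/M .
\]
On the other hand, \eqref{eq:q} and the Sherman--Morrison formula give, on $K_N$,
\[
(\Gamma+\lambda^{-1}\mathbf 1\mathbf 1^{\mathsf T})^{-1}=\Gamma^{-1}-\frac{ee^{\mathsf T}}{\lambda+|e|}=\diag(\beta\psi^2)(I-q_\lambda),
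\]
where
\[
q_\lambda(x,y)=q(x,y)+\Big(1-\sum_zq(x,z)\Big)\frac{e(y)}{\lambda+|e|}.
\]
By Lemma~\ref{le:green}, \eqref{eq:gpsi} and $M\ge N^d$, we conclude that $q_{N,\lambda}=q_\lambda+o(1)$.

The kernel $q_\lambda$ is the Laplace transform of one step of the record described in Section~\ref{sec:wired}. In both models the holding times are independent exponential variables with parameters $\beta_x$, and on the torus they are negligible compared with $M$. Given the environment, the joint Laplace transform of finitely many steps is a product of one-step transforms. By bounded convergence, the $K_N$-record with labels $T/M$ converges to the record of the interlacement on the disjoint union, with labels $t$.

That interlacement is a superposition of $m+1$ independent ones, each of which visits its window infinitely often. This proves part (a) with the labels $T/M$ and $t$ in place of the $u_k$.

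\emph{Step 2: the original clock.}
At exchangeable time $tM$, the original time divided by $N^d$ is
\[
U_N(t)=N^{-d}\sum_{x\in\T_N}\big(\sqrt{1+\ell_x(tM)}-1\big).
\]
We claim that $U_N(t)\to\sqrt{1+t}-1$ in probability. By monotonicity in $t$, the convergence is then locally uniform, and part (a) follows from Step~1.

Let $x_N,y_N$ be any sequences whose distances from each other and from $0$ tend to infinity. Almost surely no trajectory meeting a given window has label exactly $t$. So Step~1 shows that $(\ell_{x_N}(tM),\ell_{y_N}(tM))$ converges in law to two independent copies of $\ell_0^{\,t}$ under $\bP$. Computing first and second moments gives, for each $a>0$,
\[
N^{-d}\sum_x\min\big(a,\sqrt{1+\ell_x(tM)}\big)\longrightarrow\bE\min\big(a,\sqrt{1+\ell_0^{\,t}}\big)\quad\text{in }L^2 .
\]
Since $\sum_x\ell_x(tM)=tM$, the truncation changes the left-hand side by at most $(1+tM/N^d)/a$. The variables $M/N^d$ are tight by Lemma~\ref{le:flat}. Letting $a\to\infty$ and using Lemma~\ref{le:mean} proves the claim.
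\end{proof}

\begin{proof}[Proof of part (b)]
By Theorem~\ref{thm:critical} and Fact~\ref{fact:SZ}, $\psi\equiv0$ a.s.\ on $\Z^d$. By translation invariance, the expected fraction of visited vertices equals the probability $p_N$ that VRJP with a uniform starting point visits $0$ by time $uN^d$.

Fix $r$, and put $U=B(r)\setminus\{0\}$ and $J=\T_N\setminus U$. Condition on the starting point lying in $J$, an event whose probability tends to one. Then $\beta_U$ is independent of the starting point and distributed as under $\nu$. Given $\beta_U$, the trace on $J$ is a VRJP with weights $C^J$ and uniform starting point. Its clock $\sum_{x\in J}(L_x-1)$ does not exceed the original one.

Until it first visits $0$, the trace jumps from $y$ to $0$ at rate $C^J_{y0}$. By Lemma~\ref{le:identities}(b), its position is uniform on $J$ at almost every time. Hence the conditional probability of a visit to $0$ by time $uN^d$ is at most
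\[
\frac{1+uN^dw_r}{|J|},\qquad\text{where }w_r=\sum_{y\in J\setminus\{0\}}C^J_{y0}.
\]
This gives $\limsup_Np_N\le E\min(1,uw_r)$. Finally, under $\nu$,
\[
w_r=\frac{\psi_{B(r)}(0)}{\Gh_{B(r)}(0,0)}\le2\beta_0\,\psi_{B(r)}(0)\longrightarrow0\quad\text{a.s.\ as }r\to\infty . \qedhere
\]
\end{proof}

\appendix
\section{Two identities for the local times}\label{sec:app}

Part (a) of the next lemma goes back to Davis and Volkov \cite{DV} in the case of two vertices. The symmetry in part (b) is also visible in the isomorphism theorem of \cite{BHS}. We give proofs for completeness.

\begin{lemma}\label{le:identities}
Consider VRJP on a finite connected graph.
\begin{enumerate}
\item[(a)] If $\tau=\inf\{s:L_x(s)>a\}$ with $a\ge1$, then $E_x[L_y(\tau)]=a$ for all $y$.
\item[(b)] For almost every $s$, one has $P_x(Y_s=y)=P_y(Y_s=x)$. In particular, if $Y_0$ is uniform, then so is $Y_s$.
\end{enumerate}
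\end{lemma}
\begin{proof}
The ergodic theorem for $Q^g$ gives $g(y)/g(x)=\lim_{s\to\infty}L_y(s)/L_x(s)$ a.s. Also, $E_x[g(y)/g(x)]=1$ for any weights, by Fact~\ref{fact:finite}(a). So Lemma~\ref{le:restart} yields, for any starting point $o$ and any finite stopping time $\tau$,
\begin{equation}\label{eq:post}
E_o[g(y)/g(x)\mid\F_\tau]=L_y(\tau)/L_x(\tau)\quad\text{on }\{Y_\tau=x\}.
\end{equation}
Taking $o=x$ and expectations proves (a).

For (b), let $\Phi\ge0$ be a function of the local times at exchangeable time $T$. Reversibility gives
\[
g(x)^2Q_x^g[\Phi;Z_T=y]=g(y)^2Q^g_y[\Phi;Z_T=x].
\]
By Fact~\ref{fact:finite}(a) and \eqref{eq:post},
\[
E_x[\Phi;Z_T=y]=E_y\Big[\frac{g(y)}{g(x)}\Phi;Z_T=x\Big]=E_y\Big[\frac{L_y}{L_x}\Phi;Z_T=x\Big].
\]
Take $\Phi=F(s)/(2L_y)$, where $s=\sum_z(L_z-1)$ and $F\ge0$, and integrate over $T$. Since $dT=2L_{Y_s}\,ds$, we obtain $\int F(s)P_x(Y_s=y)\,ds=\int F(s)P_y(Y_s=x)\,ds$.
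\end{proof}

\end{document}
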